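\documentclass[12pt]{article}
\title{A dimension-free finiteness theorem on symplectic singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Prop}[Thm]{Proposition}
\newcommand{\C}{\mathbf{C}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\HH}{\mathbf{H}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\vol}{\mathrm{vol}}

\begin{document}
\maketitle

\begin{abstract}
The volume density of a singularity is its normalized volume divided by that of a smooth point. We prove that, up to smooth factors and quotients by finite groups of bounded order, only finitely many symplectic singularities have density at least a given $\epsilon>0$, in all dimensions together. The reason is that a locally simply connected symplectic singularity of dimension $2n$ without smooth factor has density at most $C/\sqrt n$ for an absolute constant $C$. This order of decay is optimal.

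For the proof we expand functions along a twistor line and degenerate its formal neighbourhood to a monomial model. We then bound the density of the model by estimates for random walks.
\vspace{0.2cm}

{\em 2020 Mathematics Classification}: 14B05, 14J17, 14J42, 53C26, 53C28
\end{abstract}

\section{Introduction}

A normal complex variety is symplectic if its regular locus carries a holomorphic symplectic form which extends to a regular 2-form on a resolution \cite{Be}. It is conical if it is the spectrum of a positively graded ring and the form is homogeneous. By a symplectic singularity we mean the analytic germ $X$ of a symplectic variety at a point. We say that $X$ has a smooth factor if $X\cong X'\times \C^2$ for a symplectic singularity $X'$. The local fundamental group of $X$ is the fundamental group of the regular part of a small neighbourhood of the point. It is finite by \cite{Br}.

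The {\em volume density} of a klt singularity $X$ of dimension $N$ is
$$\theta(X):=N^{-N}\inf_v A_X(v)^N\vol(v),$$
where $v$ runs over the valuations centred at the point and $A_X$ is the log discrepancy. The infimum is Li's normalized volume \cite{Li}. One has $0<\theta(X)\le 1$, with equality only at smooth points \cite{LX}. We give a point density $1$.

Namikawa \cite{Na} proved that the conical symplectic varieties of a given dimension and a given maximal weight are finite in number. Xu and Zhuang showed that every symplectic singularity is a K-semistable cone \cite{XZ3}, and that K-semistable cones of a given dimension and density at least $\epsilon$ are bounded \cite{XZ2}. So Namikawa's theorem can now be stated without a grading: {\em in each dimension}, only finitely many symplectic singularities have $\theta\geq\epsilon$. All these results rest on the boundedness of Fano varieties, for which the dimension has to be fixed. We show that for symplectic singularities it does not have to be fixed.
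\vspace{0.2cm}

{\bf Theorem 1}. {\em For each $\epsilon>0$ there is a finite list of pairs $(Y,G)$, where $Y$ is a conical symplectic variety or a point and $G$ is a finite group acting on $Y$, with the following property. Every symplectic singularity of any dimension with $\theta\geq\epsilon$ is isomorphic to the vertex of $(Y\times W)/G$, for a pair in the list and a symplectic representation $W$ of $G$.}
\vspace{0.2cm}

This comes from a bound for the dimension in terms of the density.
\vspace{0.2cm}

{\bf Theorem 2}. {\em There is an absolute constant $C$ with the following property. Let $X$ be a symplectic singularity with local fundamental group $G$. Then $X\cong (Y\times W)/G$, where $W$ is a symplectic vector space, $Y$ is conical symplectic or a point, and
$$\theta(Y)=|G|\,\theta(X),\qquad \dim Y\le C/\theta(Y)^2 .$$}

{\bf Corollary 3}. {\em (i) The densities of all symplectic singularities of all dimensions have $0$ as their only accumulation point.

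(ii) Consider the symplectic singularities without smooth factor which have trivial local fundamental group or admit a symplectic resolution. They satisfy $\theta(X)\le C'/\sqrt{\dim X}$ for an absolute constant $C'$. For each $\epsilon>0$, only finitely many of them have $\theta\geq\epsilon$.}
\vspace{0.2cm}

No singularity is assumed to be isolated in these statements.
\vspace{0.2cm}

{\bf Examples}. (1) The minimal nilpotent orbit closure of $\mathfrak{sl}_{n+1}$, $n\geq 2$, is a locally simply connected isolated singularity of dimension $2n$. Its density is $4^{-n}\binom{2n}{n}\sim 1/\sqrt{\pi n}$. So the exponents in Theorem 2 and Corollary 3 are optimal. Our constant $C$ is very large, and we do not know whether this example is the exact maximum.

(2) The singularity $\C^{2n}/\pm1$ has density $1/2$ for every $n$. So $W$ cannot be omitted from Theorem 1.

(3) The symplectic form is essential. The ordinary double point of dimension $N\geq 3$ is a locally simply connected K-polystable cone, and its density $2(1-1/N)^N$ tends to $2/e$.
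\vspace{0.2cm}

The proof has three parts. We start from Odaka's recent theorem \cite{Od} that a symplectic singularity is a hyperk\"ahler cone. In \S 2 we find a twistor line in the regular locus. Its formal neighbourhood is glued from two charts, and at least $\dim Y$ of the gluing functions have linearly independent non-linear terms (Proposition \ref{rank}). In \S 3 we add free variables and degenerate the gluing to a translation by monomials, keeping the number $r$ of independent terms. In \S 4 we prove that such a model has density $O(r^{-1/2})$ (Proposition \ref{main}). The exponent $1/2$ comes from the probability that a random walk stays positive for $r$ steps. In \S 5 we combine this with \cite{Na} and \cite{XZ2}.

Bounding a volume through the neighbourhood of a rational curve is an idea used by Li and Miao \cite{LM} for minimal rational curves on Fano manifolds. Their gain comes from an unbalanced normal bundle. A twistor line has the normal bundle of a line in projective space, so our gain has to come from higher order terms. Rational curves of the same kind are central to the solution of the LeBrun--Salamon conjecture \cite{OAI}, \cite{HLW}. Borel fixed degenerations and the relation between initial ideals and regular triangulations (cf. \cite{St}) are standard tools.

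We need the quaternionic action on a dense open subset of the cone (Lemma \ref{action}). Namikawa and Odaka constructed this action under additional hypotheses and conjectured it in general \cite[Theorem 6.16, Conjecture 4.11]{NO}. The preprint \cite{Liu}, which is cited in \cite{Od} and which we have not seen, appears to treat the same question. We prove what we need and claim no priority for that step.

\section{Twistor lines}

We use the following result. It is \cite[Corollary 1.3 and Lemma 2.1]{Od}, together with the polynomial lower bound for the metric in \cite[\S 2.3]{Od}, which gives (c).
\vspace{0.2cm}

{\bf Theorem} (Odaka). {\em Every symplectic singularity of dimension $N=2n$ is isomorphic to the vertex $0$ of an affine symplectic variety $X=\mathrm{Spec}\,R$ with a good torus action and a Reeb vector, which grades $R$ by real weights, such that the following hold. Put $X^\circ:=X_{reg}-\{0\}$.

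(a) The valuation given by the weights has log discrepancy $N$ and minimizes the normalized volume.

(b) $X^\circ$ has a hyperk\"ahler cone metric $(g,I,J,K)$ with radius $\rho$, where $I$ is the given complex structure and $\xi_0:=\rho\partial_\rho$ acts on $R$ by the weights. The function $\rho^2$ extends to a locally bounded plurisubharmonic function on $X$. Moreover $\rho$ is comparable to a continuous proper function on $X$ which vanishes only at $0$.

(c) Let $h:=\sum|f_i|^2$, where the $f_i$ generate the ideal of $X-X^\circ$. On an annulus $\{a\le\rho\le b\}\subset X^\circ$ with $a>0$ we have $|\nabla h|\le ch^{-A}$ for some $c,A>0$.}
\vspace{0.2cm}

We fix such an $X$. The K\"ahler form is $\omega_I=dd^c(\rho^2/2)$. The form $\omega:=\omega_J+\sqrt{-1}\omega_K$ is holomorphic of weight $2$, hence algebraic, and we use it as the symplectic form. The volume form of $g$ is a constant multiple of $\omega^n\wedge\bar\omega^n$, so it extends smoothly to a resolution. Since $g$ is a cone metric, $\nabla\xi_0=\mathrm{id}$. It follows that
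$$\xi_1:=I\xi_0,\quad \xi_2:=J\xi_0,\quad \xi_3:=K\xi_0$$
are orthogonal Killing fields of length $\rho$ which preserve $\rho$. The fields $\xi_0,\dots,\xi_3$ have the same brackets as the fields $q,iq,jq,kq$ on $\HH^*=\HH-\{0\}$. The first two come from the torus action and are complete. We must show that the flows of the other two usually avoid the singular locus.

\begin{Lem}\label{energy} The function $|\nabla\log h|^2$ is integrable on every annulus.
\end{Lem}

{\em Proof}. Let $\chi=\chi(\rho)$ be a smooth function which is $1$ on the annulus and is supported in a larger one. Let $Q\subset X$ be a compact neighbourhood of the closure of the larger annulus. We rescale $h$ so that $\psi:=\log h\le-1$ on $Q$. Choose a smooth convex function $\gamma$ with $\gamma(s)=0$ for $s\le-1$ and $\gamma(s)=s$ for $s\geq1$. For $t\geq 2$ put $\psi_t:=\gamma(\psi+t)-t$. This function is smooth and plurisubharmonic, it is constant near $X-X^\circ$, and $\psi\le\psi_t<0$ on $Q$. On $X^\circ$ we have
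$$dd^c\psi_t\le dd^c\psi+c\,\mathbf 1_{\{|\psi+t|\le1\}}\,d\psi\wedge d^c\psi .$$

Let $\beta$ be the Euclidean K\"ahler form of an affine embedding of $X$. Take a log resolution of the ideal $(f_i)$, with exceptional divisor $E$. On it $dd^c\psi$ extends from $X^\circ$ to a smooth form, and $\partial\psi$ has logarithmic poles along $E$. Up to a constant, $\beta^{N-1}$ is a sum of terms $\eta\wedge\bar\eta$, where $\eta$ is a holomorphic $(N-1)$-form on the ambient space. Each $\eta$ restricts to zero on each component of $E$, because $\dim(X-X^\circ)\le N-2$. Hence $d\psi\wedge d^c\psi\wedge\beta^{N-1}$ is a bounded form on the resolution over $Q$. The volume of $\{|\psi+t|\le1\}$ there is exponentially small in $t$. Therefore
$$\sup_t\int_Q|\psi_t|\,dd^c\psi_t\wedge\beta^{N-1}<\infty .$$

We recall the Chern--Levine--Nirenberg inequality with a weight \cite[Chapter 3]{GZ}. Let $T$ be a closed positive current of bidimension $(q,q)$ on a ball $B$, and let $B'$ be a smaller concentric ball. If $V<0$ and $\varphi$ are bounded plurisubharmonic functions on $B$, then
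$$\int_{B'}|V|\,(dd^c\varphi)^q\wedge T\le c(B,B',q)\,\|\varphi\|_\infty^q\int_B|V|\,\beta^q\wedge T.$$
We apply it in small balls of the ambient space with $V=\psi_t$, $T=dd^c\psi_t\wedge[X]$, and $\varphi$ a local extension of $\rho^2/2$. It shows that $\int\chi^2|\psi_t|\Delta\psi_t$ is bounded independently of $t$. Here and below $\Delta=\mathrm{div}\,\nabla$ and the integrals refer to $g$.

The vector field $\chi^2\psi_t\nabla\psi_t$ has compact support in $X^\circ$. Integrating its divergence gives
$$\frac12\int\chi^2|\nabla\psi_t|^2\le\int\chi^2|\psi_t|\Delta\psi_t+2\int\psi^2|\nabla\chi|^2 .$$
The last integral is finite because the volume form is smooth on the resolution. We let $t\to\infty$ and apply Fatou's lemma. Q.E.D.

\begin{Lem}\label{action} The fields $\xi_0,\dots,\xi_3$ integrate to an action of $\HH^*$ on a dense open subset of $X^\circ$.
\end{Lem}

{\em Proof}. For $x\in X^\circ$ and $z=(z_2,z_3)\in\R^2$, let $e_x(z)$ be the image of $x$ under the time one flow of $z_2\xi_2+z_3\xi_3$, when this exists. Let $\tau(x)\in(0,\infty]$ be the radius of the largest open disc around $0$ on which $e_x$ is defined. The flows are local isometries, so the formula for the variation of a flow gives $|de_x|\le\rho(x)$. For fixed $z$, the map $x\mapsto e_x(z)$ is injective and preserves $\rho$ and the volume. By Lemma \ref{energy} and Fubini's theorem, for almost every $x$ the function $f:=-\log h\circ e_x$ has finite Dirichlet integral on $\{|z|<\min(\tau(x),T)\}$ for every $T$.

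We claim that $\tau:=\tau(x)$ is infinite for such an $x$. Otherwise there is a point $z_0$ with $|z_0|=\tau$ such that $e_x(tz_0)$ leaves every compact subset of $X^\circ$ as $t\to1$. Since $\rho$ is constant on this curve, $h$ tends to $0$ along it. By (c), $h^{A+1}\circ e_x$ is Lipschitz on the disc. Hence $f(z)\geq c_1\log(1/s)-c_2$, where $s=|z-z_0|$ and $c_1>0$. Consider a segment of length $\tau$ which starts at $z_0$ and makes an angle at most $\pi/4$ with the inner normal. On it,
$$\int_\epsilon^\tau|\partial_sf|^2\,s\,ds\geq\frac{(f(\epsilon)-f(\tau))^2}{\log(\tau/\epsilon)}\to\infty\qquad(\epsilon\to0).$$
So the Dirichlet integral is infinite. This contradiction proves the claim.

Let $L$ be the leaf through $x$ of the foliation spanned by $\xi_1,\xi_2,\xi_3$. It is locally isometric to a round 3-sphere, and its geodesics are the integral curves of the constant combinations of these fields. Consider
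$$\Psi:\{|z|<\pi/2\}\times\R\to L,\qquad \Psi(z,s)=\exp(s\xi_1)\,e_x(z),$$
and the analogous map $\Psi_0$ to $S^3\subset\HH$ with base point $1$. The map $\Psi_0$ is the universal covering of the complement of the unit circle in $\R j+\R k$. The two maps pull back $\xi_1,\xi_2,\xi_3$ to the same frame, since their differentials are determined by the brackets. A one-parameter subgroup of $S^3$ which is not tangent to $\R j+\R k$ misses the circle. It therefore lifts through $\Psi_0$, and $\Psi$ maps the lift to a complete geodesic through $x$. The remaining geodesics through $x$ are complete by the claim.

By the Hopf--Rinow theorem $L$ is complete, so it is compact with finite fundamental group. By Reeb stability the union of the compact leaves is open, and we have shown that it is dense. All four fields are complete on it, and $\HH^*$ is simply connected. Q.E.D.
\vspace{0.2cm}

Let $G:=\pi_1(X^\circ)$. Let $\tilde X=\mathrm{Spec}\,\tilde R\to X$ be the finite normal cover which extends the universal covering $\tilde X^\circ\to X^\circ$. It is a symplectic variety. The grading, the metric and the $\HH^*$-action on a dense open subset all lift to it.

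We identify $\HH$ with $\C^2$ by $q=u+vj$. An orbit map $q\mapsto q\cdot x$ is holomorphic, because $I\xi_0=\xi_1$ and $I\xi_2=\xi_3$. A function of weight $\lambda$ pulls back to a homogeneous holomorphic function of degree $\lambda$ on $\C^2-\{0\}$, which must be a polynomial. So all weights of $\tilde R$ are integers. The resulting $\C^*$-action is that of $\C^*\subset\HH^*$, and the orbit maps are algebraic.

For a finitely generated positively graded domain $S$ of dimension $d$ we write $\vol(S):=\lim_k d!\,k^{-d}\dim S_{\le k}$. It does not change when we adjoin variables of degree $1$.

\begin{Lem}\label{split} There is a $G$-equivariant decomposition $\tilde X=Y\times W$ of conical symplectic varieties, where $W$ is the dual of the space of parallel $(1,0)$-forms on $\tilde X^\circ$. The grading of $Y$ minimizes the normalized volume, and
$$\theta(Y)=\vol(\tilde R)=|G|\,\theta(X).$$
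\end{Lem}

{\em Proof}. A parallel $(1,0)$-form $\alpha$ is the differential of $\alpha(\xi_0)$. This function is holomorphic of weight $1$, so it lies in $\tilde R_1$. Thus $W^*\subset\tilde R_1$. The Poisson bracket on $W^*$ has constant values. It is non-degenerate because the space of parallel forms is stable under $\alpha\mapsto\bar\alpha\circ J$. The derivations $\{z,\cdot\}$ with $z\in W^*$ commute and lower the degree, so they are locally nilpotent. Hence $\tilde R=R_Y\otimes\mathrm{Sym}\,W^*$, where $R_Y$ is their common kernel. Both factors are graded $G$-stable Poisson subalgebras, and $Y:=\mathrm{Spec}\,R_Y$ is symplectic because $Y\times W$ is.

By the finite degree formula \cite[Theorem 1.3]{XZ1} and (a),
$$\theta(\tilde X)=|G|\,\theta(X)=|G|\,\vol(R)=\vol(\tilde R)=\vol(R_Y).$$
The grading of $Y$ has log discrepancy $\dim Y$, so $\theta(Y)\le\vol(R_Y)$. Conversely, take a valuation on $Y$ with log discrepancy $\dim Y$, and extend it to $Y\times W$ by giving weight $1$ to $W^*$. The extension has log discrepancy $N$ and the same volume. So $\theta(\tilde X)\le\theta(Y)$. Q.E.D.
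\vspace{0.2cm}

Fix a point $x_0$ of the open subset of $\tilde X^\circ$ on which $\HH^*$ acts, and put $o(q):=q\cdot x_0$. The graph of $o$ defines a section $\ell$ of the smooth morphism
$$\big((\C^2-\{0\})\times\tilde X^\circ\big)/\C^*\longrightarrow\PP^1.$$
It is a twistor line in the sense of \cite{HKLR}. The curvature tensor vanishes when one of its arguments is among $\xi_0,\dots,\xi_3$. So $o^*T\tilde X^\circ$ has a parallel frame, which is holomorphic. Since $\nabla\xi_0=\mathrm{id}$, this frame has the same weight as a constant vector field on $\C^N$. Thus the normal bundle of $\ell$ is $O(1)^{\oplus N}$.

Over an affine open subset of $\PP^1$ the formal neighbourhood of $\ell$ is isomorphic to that of the zero section in the normal bundle. So we can choose formal fibre coordinates $y=(y_1,\dots,y_N)$ over $\{u\neq0\}$ and $y'$ over $\{v\ne0\}$, homogeneous of degree $1$ and dual to the frame. They are related by
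$$y=y'-\Phi(u,v,y').$$
Each $\Phi_l$ is a power series in $y'$ of order at least $2$, with coefficients in $\C[u^{\pm1},v^{\pm1}]$, and it is homogeneous of total degree $1$. A monomial in which $v$ has a non-negative exponent can be removed by changing $y$, at the cost of terms of higher order. A monomial in which $u$ has a non-negative exponent can be removed by changing $y'$. By induction on the order we may assume that each $\Phi_l$ contains only monomials
$$u^{-i}v^{-j}(y')^\alpha,\qquad i,j\geq1,\quad|\alpha|=i+j+1 .$$

\begin{Prop}\label{rank} The series $\Phi_1,\dots,\Phi_N$ span a $\C$-vector space of dimension at least $\dim Y$.
\end{Prop}

{\em Proof}. Suppose that $\sum\lambda_l\Phi_l=0$ with $\lambda_l\in\C$. Then $\sum\lambda_ly_l=\sum\lambda_ly'_l$ is a formal function of degree $1$ along the whole graph of $o$. We pull it back by $(q,x)\mapsto(q,q\cdot x)$ and expand it in real coordinates of $x$ at $x_0$. The coefficients are holomorphic functions of degree $1$ on $\C^2-\{0\}$, so they are linear. The pullback is therefore $u\,a(x)+v\,b(x)$ with formal series $a$ and $b$.

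For fixed $q$ this series is holomorphic for the pullback of $I$ by the action of $q$. That pullback is the parallel complex structure $q^{-1}Iq$, since $\nabla\xi_1=I$, $\nabla\xi_2=J$ and $\nabla\xi_3=K$. Taking $q=1$ and $q=j$, we see that $a$ is holomorphic and $b$ is antiholomorphic for $I$. For $q=1+j$ the $(1,0)$-forms make up the graph of a parallel isomorphism $\iota:\Lambda_I^{1,0}\to\Lambda_I^{0,1}$. So $db=\iota(da)$.

Now $\nabla_Zda=0$ for $Z$ of type $(0,1)$, and $\nabla_Zdb=0$ for $Z$ of type $(1,0)$. Hence $\nabla da=0$ as a formal series. It follows that the curvature and all its covariant derivatives at $x_0$ annihilate $da(x_0)$. The metric is Einstein, hence real analytic, and $\tilde X^\circ$ is simply connected. So $da(x_0)$ is fixed by the holonomy group \cite[II.10]{KN} and extends to a parallel $(1,0)$-form. As $da(x_0)=\sum\lambda_ldy_l$, the space of relations $\lambda$ has dimension at most $\dim W=N-\dim Y$. Q.E.D.

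\section{Monomial models}

From now on $x=(x_1,\dots,x_N)$ denotes $N$ new variables, and all variables have degree $1$. Let $H$ be the vector space with basis
$$u^{-i}v^{-j}x^\alpha,\qquad i,j\geq1,\quad|\alpha|=i+j+1,$$
and let $H_d\subset H$ be the finite-dimensional subspace where $|\alpha|\le d$. For $P=(P_1,\dots,P_N)\in H^N$ we define a graded ring
$$A(P):=\{F\in\C[u^{\pm1},v,x,y]\ ;\ F(u,v,x,y-P)\in\C[u,v^{\pm1},x,y]\}$$
and its density
$$\delta(P):=\limsup_{k\to\infty}\frac{\dim A(P)_{\le k}}{\dim\C[u,v,x,y]_{\le k}} .$$
If $F\in A(P)$, the part of $F$ of highest degree in $y$ is a polynomial in $u,v,x,y$. Hence $\delta(P)\le1$.

\begin{Lem}\label{abelian} There is $P\in H^N$ such that $P_1,\dots,P_N$ span a space of dimension $r\geq\dim Y$ and $\theta(Y)\le\delta(P)$.
\end{Lem}

{\em Proof}. Let $r$ be the dimension in Proposition \ref{rank}. After a constant linear change of $y$ and $y'$ we may assume that $\Phi_l=0$ for $l>r$, and that the terms of lowest order in $y'$ of $\Phi_1,\dots,\Phi_r$ are linearly independent. Call these terms $P_l(u,v,y')$ and their orders $d_l\geq3$. For $l>r$ put $P_l:=0$ and $d_l:=2$. We regard $P_l(u,v,x)$ as an element of $H$.

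A non-zero element $f\in\tilde R[u,v,x]$ of degree $k$ has non-zero expansions $f_0(u,v,x,y)$ and $f_1(u,v,x,y')$ in the two charts. Put
$$F_0:=f_0(u,v,x,x+y),\qquad F_1:=f_1(u,v,x,x+y').$$
These are power series in $(x,y)$ and $(x,y')$, with coefficients in $\C[u^{\pm1},v]$ and $\C[u,v^{\pm1}]$ respectively. They satisfy
$$F_1(u,v,x,y')=F_0\big(u,v,x,\,y'-\Phi(u,v,x+y')\big).$$
Give weight $0$ to $u$ and $v$, weight $1$ to each $x_l$, and weight $d_l$ to $y_l$ and $y'_l$. Since every $d_l$ exceeds $1$, we have $\Phi_l(u,v,x+y')=P_l(u,v,x)+(\text{terms of weight}>d_l)$. So the parts of lowest weight of $F_0$ and $F_1$ are related by $y=y'-P$. They are polynomials in $(x,y)$ and $(x,y')$, so the first of them belongs to $A(P)_k$.

The parts of lowest weight of the elements of a finite-dimensional space span a space of the same dimension. Hence $\dim\tilde R[u,v,x]_k\le\dim A(P)_k$. We conclude by Lemma \ref{split}. Q.E.D.
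\vspace{0.2cm}

We call a finite set $D$ of monomials of $H$ {\em stable} if it is closed under the following operations, whenever the result is again a monomial of $H$:

(i) replacing a factor $x_k$ by $x_{k'}$ with $k'<k$,

(ii) replacing a factor $x_k$ by $v$,

(iii) multiplying by $u/v$.

\begin{Lem}\label{borel} The function $P\mapsto\dim A(P)_k$ is upper semicontinuous on $H_d^N$ and depends only on the span of the $P_l$. If this span has dimension $r$, there is a stable set $D=\{m_1,\dots,m_r\}$ with $\delta(P)\le\delta(m_1,\dots,m_r,0,\dots,0)$.
\end{Lem}

{\em Proof}. Let $F\in A(P)_k$. Then $\deg_yF\le k$. Moreover $F=F'(u,v,x,y+P)$, where $F'$ has no pole along $u=0$. So $u^{kd}F$ is a polynomial. Thus $A(P)_k$ is the kernel of a linear map between fixed finite-dimensional spaces which depends polynomially on $P$. This proves semicontinuity. A linear change of $y$ shows that only the span matters. We obtain upper semicontinuous functions on the Grassmannian of $r$-planes in $H_d$.

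Let $S$ be the complement of $\{u=v=0\}$ in $\mathrm{Spec}\,\C[u,v,x]$. By \v Cech cohomology $H=H^1(S/\C^*,O(1))$. The ring $A(P)$ is the ring of functions on the $\C^*$-equivariant $\mathbf G_a^N$-torsor over $S$ with class $P$. So our functions are invariant under the linear automorphisms of $S$.

Let $B$ be the group of linear substitutions which are triangular for the order $u,v,x_1,\dots,x_N$. It is connected and solvable, it acts on $S$, and it preserves $H_d$. By Borel's theorem the closure of the $B$-orbit of our $r$-plane contains a fixed point. By semicontinuity all the dimensions at this point are at least the original ones. The fixed $r$-plane is invariant under the diagonal torus, so it is spanned by a set $D$ of monomials. It is also invariant under $x_{k'}\partial_{x_k}$ $(k'<k)$, $v\partial_{x_k}$ and $u\partial_v$. So $D$ is stable. Q.E.D.

\section{The density of a monomial model}

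In this section $D=\{m_1,\dots,m_r\}$ is a stable set, with $m_l=u^{-i_l}v^{-j_l}x^{\alpha_l}$. We put $\delta:=\delta(m_1,\dots,m_r,0,\dots,0)$ and assume $\delta>0$. Our aim is the following.

\begin{Prop}\label{main} There is an absolute constant $C$ such that $r\le C\delta^{-2}$.
\end{Prop}

We first bound $\delta$ by a probability. Let $D'\subset D$ be non-empty; we identify its elements with their indices. Choose weights $w_l>0$ for $l\in D'$ and put $i_0:=\max_{l\in D'}i_l$. For $p\in\R_{\geq0}^N$, let $\sigma(p)$ be the set of $l\in D'$ for which
$$\frac{w_l+\langle p,\alpha_l\rangle}{j_l}$$
is smallest. We call $p$ {\em admissible} if the monomials $v^{-j_l}x^{\alpha_l}$ with $l\in\sigma(p)$, together with the $x_k$ with $p_k=0$, have linearly independent exponent vectors.

\begin{Lem}\label{prob} Let $e(u),e(v),e(x_k),e(y_l)$ be independent exponential random variables of mean $1$. Then $\delta$ is at most the probability that
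\begin{equation}\label{ineq}
\sum_{l\in\sigma(p)}\frac{i_l}{i_0}\,e(y_l)\ \le\ e(u)+e(v)+\sum_{p_k>0}e(x_k)
\end{equation}
holds for all admissible $p$.
\end{Lem}

{\em Proof}. We multiply the $m_l$ with $l\notin D'$ by a constant tending to $0$. By Lemma \ref{borel} we may replace them by $0$. The variables $y_l$ with $l\notin D'$ are then free parameters, and we omit them from the notation. Write $A$ for the resulting ring.

The ring $A$ has a second grading, in which $u$ has weight $1$, $y_l$ has weight $-i_l$, and the other variables have weight $0$. Let $F\in A_k$ be non-zero of weight $-\mu$. For the moment let $e(\cdot)$ denote the exponents of a monomial. Every monomial of $F$ or of $F(u,v,x,y-m)$ satisfies
\begin{equation}\label{mu}
\mu=\sum_{l\in D'}i_le(y_l)-e(u).
\end{equation}
For those of $F(u,v,x,y-m)$ we also have $e(u)\geq0$.

Put $u=1$ and call the resulting polynomial $f(v,x,y)$. We say that a polynomial has order at least $\mu$ at a point $(v,x,y)$ if its value at $(v+\epsilon^{i_0}\dot v,\ x+\epsilon^{i_0}\dot x,\ (y_l+\epsilon^{i_l}\dot y_l)_l)$ is $O(\epsilon^\mu)$ for all $\dot v,\dot x,\dot y$. This is a closed condition on the polynomial and the point, and it is invariant under rescaling the coordinates. The polynomial $f$ has order at least $\mu$ at every point $(v,x,-m(v,x))$ with $v\neq0$. Indeed $y_l+m_l$ is $O(\epsilon^{i_l})$ on such a curve, and $f$ is a combination of products $\prod(y_l+m_l)^{e_l}$ with $\sum i_le_l\geq\mu$, with coefficients in $\C[v^{\pm1},x]$.

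Let $f^w$ be the part of $f$ on which $\sum w_le(y_l)$ is largest. It is the limit of multiples of $f(v,x,(t^{-w_l}y_l)_l)$ as $t\to+0$. So $f^w$ has order at least $\mu$ at every limit of points $(v,x,(-t^{w_l}m_l(v,x))_l)$.

First keep $v$ and $x$ fixed. The limits are dense in $\{y=0\}$. So each monomial of $f^w$ satisfies $\sum i_le(y_l)\geq\mu$, that is, $e(u)\geq0$.

Next let $p$ be admissible and let $c>0$ be the minimum which defines $\sigma(p)$. Take $v=t^cv^0$ and $x_k=t^{p_k}x_k^0$, with non-zero constants $v^0,x^0_k$. Then $t^{w_l}m_l(v,x)$ equals $m_l(v^0,x^0)$ if $l\in\sigma(p)$, and it tends to $0$ otherwise. By admissibility the limits are dense in the coordinate subspace with coordinates $y_l$ $(l\in\sigma(p))$ and $x_k$ $(p_k=0)$. So each monomial of $f^w$ satisfies
$$i_0\Big(e(v)+\sum_{p_k>0}e(x_k)\Big)+\sum_{l\in D'-\sigma(p)}i_le(y_l)\geq\mu .$$
Together with (\ref{mu}) and $e(u)\geq0$, this gives (\ref{ineq}).

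For fixed $k$ and $\mu$, the polynomials $f^w$ span a space of the same dimension as the space of the $F$. Hence $\dim A_k$ is at most the number of monomials of degree $k$ in $\C[u,v,x,y]$ whose exponents lie in the polyhedral cone (\ref{ineq}). So $\delta$ is at most the proportion of the standard simplex which lies in this cone. A vector of independent exponential variables, divided by its sum, is uniformly distributed on the simplex. Q.E.D.
\vspace{0.2cm}

We apply the lemma to three kinds of subsets $D'$. For $|\beta|\geq3$ we write $[x^\beta]:=u^{-1}v^{2-|\beta|}x^\beta$. Stability implies:
\begin{quote}
$(*)$ If $u^{-i}v^{-j}x^\alpha\in D$, and $x^\beta$ with $|\beta|\geq3$ is obtained from $x^\alpha$ by deleting factors and lowering indices, then $[x^\beta]\in D$.
\end{quote}
Put $S_s:=e(u)+e(v)+e(x_1)+\dots+e(x_s)$. Let $M_q$ denote the maximum of $q$ independent exponential variables of mean $1$. For $0<\lambda<1$ we have
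\begin{equation}\label{laplace}
\E\exp(\lambda S_s)=(1-\lambda)^{-s-2},\qquad \E\exp(-\lambda M_q)=\prod_{b=1}^q\frac b{b+\lambda}\le q^{-\lambda}.
\end{equation}
To make $\sigma(p)$ select a prescribed point $z$ from a finite set of points $z'$, we use the identity
\begin{equation}\label{square}
|z'-c|^2+2\langle c-z,z'\rangle=|z'-z|^2+|c|^2-|z|^2 .
\end{equation}

\begin{Lem}\label{walk} Let $x^{\beta_1},\dots,x^{\beta_L}$ be distinct monomials of degree at least $2$ in $x_1,\dots,x_s$. Assume that $[x^{\beta_b}x_k]\in D$ for all $b\le L$ and $k\le q$. Then $q\le C(L,s)\,\delta^{-2/L}$, where $C(L,s)$ depends only on $L$ and $s$.
\end{Lem}

{\em Proof}. We may assume that $q':=\lfloor(q-s)/L\rfloor\geq1$. Choose $Lq'$ distinct variables $x_{b,k}$ $(b\le L,\ k\le q')$ among $x_{s+1},\dots,x_q$. Let $D'$ consist of the monomials $[x^{\beta_b}x_{b,k}]$, indexed by $(b,k)$. Put $j_b:=|\beta_b|-1$ and $z_b:=\beta_b/j_b\in\R^s$. The entries of $z_b$ have sum $1+1/j_b$, so the $z_b$ are distinct. Let $c:=(3,\dots,3)\in\R^s$ and
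$$w_{b,k}:=\Lambda\, j_b|z_b-c|^2+k,$$
where $\Lambda$ is large.

Fix $b\le L$ and $n\le q'$. Let $p$ be $2\Lambda(c-z_b)$ on the first $s$ variables, $\max(n-k,0)$ on $x_{b,k}$, and $0$ on the other variables. By (\ref{square}), $\sigma(p)=\{(b,k);\ k\le n\}$, and $p$ is admissible. So (\ref{ineq}) implies
$$\sum_{k\le n}\big(e(y_{b,k})-e(x_{b,k})\big)\le S_s\qquad(b\le L,\ n\le q').$$
The left sides are $L$ independent symmetric random walks with a fixed step distribution, and they are independent of $S_s$. By the gambler's ruin estimate \cite[Theorem 5.1.7]{LL}, such a walk stays below a level $S\geq0$ for $q'$ steps with probability at most $c_0(1+S)/\sqrt{q'}$, where $c_0$ is absolute. Hence $\delta\le c_0^L\,\E\big[(1+S_s)^L\big]\,(q')^{-L/2}$. Q.E.D.

\begin{Lem}\label{points} Let $D_s$ be the set of elements of $D$ which involve no $x_k$ with $k>s$. Then $|D_s|\le C_1(10^s/\delta)^{4/3}$ for an absolute constant $C_1$.
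\end{Lem}

{\em Proof}. Assume $D_s\neq\emptyset$. We first show that the integer vector $(j,\alpha)$ is primitive for at least $1/12$ of its elements. Suppose that a prime $\pi$ divides $j$ and $\alpha$. Then it divides $i+1$. Let $x_k$ be the first variable which occurs in $x^\alpha$. By stability, multiplication by
$$(v/x_k)^a(u/v)^b,\qquad0\le a\le\pi-1,\quad0\le b\le\pi-2,$$
gives $\pi(\pi-1)$ elements of $D_s$. From the exponents of any of them modulo $\pi$ one recovers $a$ and $b$, and also $k$ if $a>0$. So one recovers the original element. Thus $\pi$ divides $(j,\alpha)$ for at most $|D_s|/(\pi(\pi-1))$ elements. The sum of $1/(g(g-1))$ over all integers $g\geq2$ is $1$. Omitting $g=4$ shows that the sum over the primes is at most $11/12$.

By operation (iii), $i_l\le|D_s|$ on $D_s$. So there is a set $D'\subset D_s$ of elements with primitive vectors such that $0.9\,i_0\le i_l\le i_0$ on $D'$ and
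$$|D'|\geq c_1|D_s|/\log(2|D_s|),$$
with $c_1>0$ absolute. The points $z_l:=\alpha_l/j_l\in\R^s$, $l\in D'$, are distinct. Choose $c\in\R^s$ with entries larger than all their entries, and put $w_l:=j_l|z_l-c|^2$. By (\ref{square}), the vector $p=2(c-z_l)$, extended by zero, has $\sigma(p)=\{l\}$. It is admissible. So (\ref{ineq}) implies $0.9\max_{l\in D'}e(y_l)\le S_s$. By Markov's inequality and (\ref{laplace}),
$$\delta\le\E\exp(0.9\,S_s)\cdot\E\exp(-0.81\,M_{|D'|})\le10^{s+2}\,|D'|^{-0.81}.$$
Since $1/0.81<4/3$, the lemma follows. Q.E.D.

\begin{Lem}\label{paths} Let $K\geq4$ be even and $t\geq1$. Assume that an element of $D$ has at least $K$ factors $x_k$ with $k>K(t+1)$, counted with multiplicity. Then $\delta\le4\,(512/K)^{Kt/4}$.
\end{Lem}

{\em Proof}. Rename the first $s:=K(t+1)$ variables as $x_{b,a}$ with $1\le b\le K$ and $0\le a\le t$. By $(*)$, $D$ contains $[x_{1,n_1}\cdots x_{K,n_K}]$ for every $n\in\{0,\dots,t\}^K$. Let $D'$ consist of these monomials. Put $w_n:=(Kt)^2+1-|n|^2$, where $|n|=\sum n_b$.

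Consider a lattice path from $(0,\dots,0)$ to $(t,\dots,t)$ in which each step raises one coordinate by $1$. Put $p_{b,0}:=1$, and put $p_{b,a}-p_{b,a-1}:=2\kappa-1$ if the $\kappa$-th step raises the $b$-th coordinate to $a$. Let $p$ be $0$ on the other variables. Then $\langle p,\alpha_n\rangle-K$ is a sum of $|n|$ distinct positive odd numbers. It is therefore at least $|n|^2$, with equality exactly when $n$ lies on the path. So $\sigma(p)$ is the path. Each step introduces a new variable, so $p$ is admissible. Thus (\ref{ineq}) says that the sum of the $e(y_n)$ along every path is at most $S_s$.

We choose a path greedily. Before each of the first $Kt/2$ steps, at least $K/2$ coordinates can still be raised. Among the first $K/2$ of them, raise the one which leads to the largest $e(y_n)$. Different steps inspect different values of $|n|$. So the values collected in these steps are $Kt/2$ independent copies of $M_{K/2}$, and they are independent of $S_s$. By Markov's inequality and (\ref{laplace}) with $\lambda=1/2$,
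$$\delta\le2^{K(t+1)+2}\,(K/2)^{-Kt/4}\le4\,(512/K)^{Kt/4}.$$
Q.E.D.
\vspace{0.2cm}

{\em Proof of Proposition \ref{main}}. Put $K:=512\cdot10^{32}$ and $L:=4K$. All implied constants below are absolute.

Let $t$ be the least positive integer with $4\cdot10^{-8Kt}<\delta$, and put $s:=K(t+1)$. By Lemma \ref{paths}, every element of $D$ has fewer than $K$ factors $x_k$ with $k>s$. By the choice of $t$ we have $10^s=O(\delta^{-1/8})$. So Lemma \ref{points} gives
$$|D_s|=O(\delta^{-3/2}).$$

Write an element of $D$ as $u^{-i}v^{-j}x^\beta x_q$, where $q$ is the largest index which occurs. Call it {\em short} if $|\beta|\le L$ and $x^\beta$ involves only $x_1,\dots,x_L$.

For the short elements there are $O(1)$ possibilities for $(i,j,\beta)$. By $(*)$, $[x_1^2x_k]\in D$ for all $k\le q$. So Lemma \ref{walk}, applied to the single monomial $x_1^2$, gives $q=O(\delta^{-2})$. Hence there are $O(\delta^{-2})$ short elements.

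Now consider an element which is not short. If $|\beta|>L$, then by $(*)$ Lemma \ref{walk} applies to $x_1^2,\dots,x_1^{L+1}$. If $x^\beta$ involves a variable of index greater than $L$, it applies to $x_1x_1,\dots,x_1x_L$. In both cases $q\le Q$ for an integer $Q=O(\delta^{-2/L})$. Replacing all factors $x_k$ with $k>s$ by $x_1$ maps our element into $D_s$. The element is determined by its image and by the list of the replaced indices, which has fewer than $K$ entries, each at most $Q$. So the number of elements which are not short is at most
$$Q^K\,|D_s|=O(\delta^{-1/2})\cdot O(\delta^{-3/2})=O(\delta^{-2}).$$
Q.E.D.

\section{Finiteness}

{\em Proof of Theorem 2}. Lemma \ref{split} gives the decomposition and the equality $\theta(Y)=|G|\,\theta(X)$. By Lemmas \ref{abelian} and \ref{borel} there is a stable set with at least $\dim Y$ elements and with $\delta\geq\theta(Y)$. Proposition \ref{main} gives $\dim Y\le C/\theta(Y)^2$. Q.E.D.
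\vspace{0.2cm}

The next statement combines two known theorems.

\begin{Prop}\label{fixed} {\em (Namikawa \cite{Na}, Xu--Zhuang \cite{XZ2})} Fix $d$ and $\epsilon>0$. Consider the conical symplectic varieties of dimension $2d$ with $\theta\geq\epsilon$ whose form has weight $2$ and whose grading minimizes the normalized volume. They are finite in number, up to graded symplectic isomorphism.
\end{Prop}

{\em Proof}. These are K-semistable Fano cones. By \cite[Theorem 1.1]{XZ2} they are fibres of finitely many flat families of finite type with a fibrewise good torus action, and their gradings are given by Reeb vectors of these tori. After stratifying the bases, the characters of a system of generators and the multigraded Hilbert series are constant in each family. So are the volume and the log discrepancy as functions on the Reeb cone. The minimizer of the normalized volume is unique up to scale \cite{XZ1}, and the condition that its log discrepancy is $2d$ fixes the scale. Hence the maximal weights are bounded, and the main theorem of \cite{Na} applies. Q.E.D.
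\vspace{0.2cm}

{\em Proof of Theorem 1}. Let $\theta(X)\geq\epsilon$ and write $X=(Y\times W)/G$ as in Lemma \ref{split}. Then $\epsilon\le\theta(Y)\le1$, $|G|\le1/\epsilon$ and $\dim Y\le C/\epsilon^2$. By Proposition \ref{fixed} there are finitely many possibilities for $Y$. The graded symplectic automorphisms of $Y$ form a complex linear algebraic group. The homomorphisms from a finite group to such a group fall into finitely many conjugacy classes, since each class is open by the vanishing of $H^1$. So there are finitely many pairs $(Y,G)$. Q.E.D.
\vspace{0.2cm}

{\em Proof of Corollary 3}. (i) We have $\theta(X)=\theta(Y)/|G|$. By the preceding proof this takes only finitely many values greater than or equal to $\epsilon$.

(ii) Since $X$ has no smooth factor, $W^G=0$. We claim that $\dim W\le2\log_2|G|$. This is clear if $G$ is trivial.

Suppose that $X$ has a symplectic resolution. Let $\pi:Z\to U$ be its restriction over a small contractible neighbourhood $U$ of the point. Then $Z$ is simply connected by \cite{Ta}. Let $G_0\subset G$ be the normal subgroup generated by the elements whose fixed locus in $Y\times W$ has codimension at most $2$. The map $(Y\times W)/G_0\to X$ is \'etale outside a subset $\Sigma$ of codimension at least $3$. A symplectic resolution is semismall \cite{Ka}, so $\pi^{-1}(\Sigma)$ has codimension at least $2$. Hence $Z-\pi^{-1}(\Sigma)$ is simply connected. So is $U-\Sigma$, because $\pi$ is proper with connected fibres. It follows that $G=G_0$.

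Therefore $G$ is generated by at most $\log_2|G|$ elements, each of which fixes a subspace of $W$ of codimension at most $2$. As $W^G=0$, the claim follows. We obtain
$$\dim X=\dim Y+\dim W\le\frac C{\theta(X)^2}+2\log_2\frac1{\theta(X)}\le\frac{C+2}{\theta(X)^2}.$$
If $\theta(X)\geq\epsilon$, the dimension is thus bounded, and Proposition \ref{fixed} applies to $X$ itself. Q.E.D.

\begin{thebibliography}{HKLR}

\bibitem[Be]{Be} Beauville, A.: Symplectic singularities, Invent. Math. {\bf 139} (2000), 541--549.

\bibitem[Br]{Br} Braun, L.: The local fundamental group of a Kawamata log terminal singularity is finite, Invent. Math. {\bf 226} (2021), 845--896.

\bibitem[GZ]{GZ} Guedj, V., Zeriahi, A.: Degenerate complex Monge--Amp\`ere equations, EMS Tracts in Mathematics {\bf 26}, 2017.

\bibitem[HKLR]{HKLR} Hitchin, N., Karlhede, A., Lindstr\"om, U., Ro\v cek, M.: Hyperk\"ahler metrics and supersymmetry, Comm. Math. Phys. {\bf 108} (1987), 535--589.

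\bibitem[HLW]{HLW} Hu, Z., Liu, K., Wan, X.: Transverse rational curves and the homogeneity of contact Fano manifolds, arXiv:2610.38736.

\bibitem[Ka]{Ka} Kaledin, D.: Symplectic singularities from the Poisson point of view, J. Reine Angew. Math. {\bf 600} (2006), 135--156.

\bibitem[KN]{KN} Kobayashi, S., Nomizu, K.: Foundations of differential geometry I, Interscience, 1963.

\bibitem[LL]{LL} Lawler, G., Limic, V.: Random walk: a modern introduction, Cambridge University Press, 2010.

\bibitem[Li]{Li} Li, C.: Minimizing normalized volumes of valuations, Math. Z. {\bf 289} (2018), 491--513.

\bibitem[LM]{LM} Li, C., Miao, M.: On the volume of K-semistable Fano manifolds, arXiv:2506.17420.

\bibitem[Liu]{Liu} Liu: Quaternionic structures on conical symplectic singularities, preprint, October 2026 (as cited in \cite{Od}).

\bibitem[LX]{LX} Liu, Y., Xu, C.: K-stability of cubic threefolds, Duke Math. J. {\bf 168} (2019), 2029--2073.

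\bibitem[Na]{Na} Namikawa, Y.: A finiteness theorem on symplectic singularities, Compos. Math. {\bf 152} (2016), 1225--1236.

\bibitem[NO]{NO} Namikawa, Y., Odaka, Y.: Canonical torus action on symplectic singularities, arXiv:2503.15791.

\bibitem[Od]{Od} Odaka, Y.: Symplectic singularity as hyperK\"ahler cone, arXiv:2610.35510.

\bibitem[OAI]{OAI} OpenAI: Contact Fano manifolds and the LeBrun--Salamon conjecture, preprint, September 2026.

\bibitem[St]{St} Sturmfels, B.: Gr\"obner bases and convex polytopes, University Lecture Series {\bf 8}, Amer. Math. Soc., 1996.

\bibitem[Ta]{Ta} Takayama, S.: Local simple connectedness of resolutions of log-terminal singularities, Internat. J. Math. {\bf 14} (2003), 825--836.

\bibitem[XZ1]{XZ1} Xu, C., Zhuang, Z.: Uniqueness of the minimizer of the normalized volume function, Camb. J. Math. {\bf 9} (2021), 149--176.

\bibitem[XZ2]{XZ2} Xu, C., Zhuang, Z.: Boundedness of log Fano cone singularities and discreteness of local volumes, arXiv:2404.17134.

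\bibitem[XZ3]{XZ3} Xu, C., Zhuang, Z.: Stable degeneration, non-degenerate forms, and Kaledin's conjecture, with an appendix by H. Guenancia, arXiv:2606.02401.

\end{thebibliography}

\end{document}
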